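\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{Maintheorem*}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title{Sasaki-Einstein metrics on the $5$-sphere up to finitely many families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
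We determine all Sasaki-Einstein metrics on the $5$-sphere apart from finitely many deformation families.
\end{abstract}

\maketitle

\section{Introduction}

A compact Riemannian manifold is Sasaki-Einstein if the metric cone over it is Ricci-flat and K\"ahler. Together with its vertex, this cone is an affine variety $X$ with an isolated Kawamata log terminal (klt) singularity, and the manifold is the link of $X$. The Reeb vector field generates a torus of automorphisms of $X$. When this torus is $\C^*$, the metric is called quasi-regular. It is then the lift of a K\"ahler-Einstein metric on the Fano orbifold $(Y,\Delta)=(X\setminus 0)/\C^*$, whose existence is an algebraic matter.

\begin{theorem}[\cite{Be16}, \cite{Ko05}, \cite{LT19}, \cite{LTW22}, \cite{LXZ22}]\label{theorem:YTD}
Let $X$ be an isolated klt singularity with a $\C^*$-action contracting it to the vertex. If $(Y,\Delta)$ is K-stable, then the link has a Sasaki-Einstein metric whose Reeb field generates the action. The converse holds if the action does not extend to a $2$-dimensional torus.
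\end{theorem}

In dimension five, most of the effort has gone into deciding which manifolds carry such a metric. For simply connected rational homology spheres this was settled by Park and Won (\cite{PW21}), after work of Boyer, Galicki, Koll\'ar and Nakamaye (\cite{BGK05}, \cite{BN10}, \cite{Ko05}). See also \cite{JKPW}.

The next problem is to find all the metrics on a given manifold. In the introduction of \cite{Ko05}, Koll\'ar asked for all the Seifert bundle structures over Fano orbifolds on a given manifold. He regarded the problem as hopeless and singled out $S^5$ as probably the hardest case. Boyer, Galicki and Koll\'ar found $68$ families of Sasaki-Einstein metrics on $S^5$ (\cite{BGK05}), and the number later grew to $82$ (\cite{BMK16}, \cite{GK07}). Collins and Sz\'ekelyhidi then found an infinite series, and S\"u\ss{} showed that it contains all the non-round metrics with additional symmetry.

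\begin{theorem}[\cite{CS19}, \cite{Su}]\label{theorem:CS}
For coprime $p,q\geq 2$, the link of $xy+z^p+w^q=0$ is $S^5$, and it has a Sasaki-Einstein metric if and only if $p<2q$ and $q<2p$. Every other non-round Sasaki-Einstein metric on $S^5$ is quasi-regular, and its $\C^*$-action does not extend to a $2$-dimensional torus.
\end{theorem}

This is the only infinite series on $S^5$ that we know of in the literature. For higher dimensional spheres see \cite{LST}.

We measure the volume of a Sasaki-Einstein $5$-manifold by $\nu=27\,\mathrm{Vol}/\pi^3$. This is the normalized volume of the cone, and it can be computed from the $\C^*$-action alone.

\begin{theorem}[\cite{XZ24}]\label{theorem:XZ}
For each $\epsilon>0$, the cones of Sasaki-Einstein $5$-manifolds with $\nu\geq\epsilon$ form finitely many algebraic families.
\end{theorem}

So a classification up to finitely many families is the same as a classification in small volume. To state ours, we introduce two constructions of orbifolds.

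\begin{definition}\label{definition:E}
Let $Z$ be a smooth del Pezzo surface of degree $d$, let $B\in|-K_Z|$ be a smooth curve, and let $o\in B$. Let $G\subset\mathrm{Aut}(Z)$ be a cyclic group of order $e$ that preserves $B$ and $o$. Assume that
\begin{itemize}
\item $G$ acts on $B$ through a group of order $n\in\{3,4,6\}$;
\item $\Pic(Z)^G=\Z K_Z$;
\item every curve other than $B$ that is fixed pointwise by a non-trivial element of $G$ has rational image in $Z/G$.
\end{itemize}
Put $\beta=e/n$. Let $\alpha>d\beta$ be an integer such that $G$ acts at $o$ as $\frac1e(\alpha,\beta)$, in coordinates whose first member defines $B$. Blow up $o$ with weights $(\alpha,\beta)$, divide by $G$, and contract the image of $B$. Call the resulting surface $Y$, and let $\Delta$ be the closure of the branch divisor of $Z\setminus B\to(Z\setminus B)/G$. We say that $(Y,\Delta)$ is of \emph{elliptic type}.
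\end{definition}

\begin{definition}\label{definition:N}
Let $(a,b,k)$ be one of
\[(1,5,1),\quad(1,6,1),\quad(1,7,1),\quad(1,8,1),\quad(2,3,1),\quad(1,2,2).\]
Let $m_1,m_2$ be positive integers such that $m_1,m_2,k$ are pairwise coprime, $\gcd(abk,bm_1,am_2)=1$, and
\[r:=abk\,m_1m_2-am_2^2-bm_1^2>0.\]
Let $B_1,B_2$ be the first two coordinate lines of $\PP(m_1,m_2,k)$. Blow up a general point of $B_1$ with weights $(a,1)$ and a general point of $B_2$ with weights $(b,1)$, where the first weight is that of the equation of the line. Then contract $B_1\cup B_2$. We say that the resulting surface $Y$, with $\Delta=0$, is of \emph{nodal type}.
\end{definition}

Each of these orbifolds is the quotient of a unique cone with link $S^5$ (Section~\ref{section:one}). The volumes are
\[\nu=\frac{d(e-\beta)^3}{e\alpha(\alpha-d\beta)}\qquad\text{and}\qquad\nu=\frac{a^2b^2k^3}{r},\]
respectively.

\begin{Maintheorem*}
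There is $\epsilon>0$ such that the cones of the Sasaki-Einstein metrics on $S^5$ with $\nu<\epsilon$ are exactly those cones in the following list that have $\nu<\epsilon$.
\begin{enumerate}
\item The cones in the table below. Here $p,q\geq5$ are coprime, $\deg z=2q$ and $\deg w=2p$. In $\mathrm{A}$ we take $\deg x=\deg y$, and in $\mathrm{D}_3$ we require $\lambda\neq\pm2$.
\[\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|l}
\mathrm{A}& xy+z^p+w^q=0& p<2q,\ \ q<2p\\
\mathrm{D}_1& x^2+zy^2+z^p+w^q=0& q\text{ odd},\ \ p-1\leq q<4p\\
\mathrm{D}_2& x^2+zy^2+w^{\frac{q+1}{2}}y+z^{p-1}w=0& q\text{ odd},\ \ p-2\leq q\leq 4p-3\\
\mathrm{D}_3& x^2+zy^2+(w^q+\lambda z^p)y+z^{2p-1}=0& q\text{ odd},\ \ p-1\leq q<4p\\
\mathrm{F}& x^2+z^{\frac p2-1}y-wt=y^2+w^{q-2}+zt=0& p\text{ even},\ \ p<2q,\ \ q\leq 2p+3
\end{array}\]
\item The cones over orbifolds of elliptic type.
\item The cones over surfaces of nodal type.
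\end{enumerate}
All other Sasaki-Einstein metrics on $S^5$ belong to finitely many families.
\end{Maintheorem*}

\begin{corollary}
\begin{enumerate}
\item The number of moduli of a family of Sasaki-Einstein metrics on $S^5$ is bounded by a universal constant.
\item There are infinitely many Sasaki-Einstein metrics on $S^5$ whose cones are not hypersurface singularities.
\end{enumerate}
\end{corollary}
\begin{proof}
The only continuous parameters in the list are $\lambda$ and the moduli of the pairs $(Z,B)$. The cones $\mathrm F$ have embedding dimension five, and their volumes tend to zero.
\end{proof}

\begin{remark}
The constant $\epsilon$ is not made explicit, and we do not list the finitely many remaining families. The pairs $(Z,G)$ that can occur in Definition~\ref{definition:E} are among those classified in \cite{DI09}. For instance, the surface $x^2+y^3+z^6+zt^5=0$ in $\PP(3,2,1,1)$ with a group of order $30$ gives the cones $x^2+y^3+zw(z^5+w^m)=0$ with $5\nmid m$.
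\end{remark}

\section{Strategy for the proof of the Main Theorem}

From now on, a \emph{cone} is a $3$-dimensional isolated klt singularity $X=\Spec R$, where $R=\bigoplus_{k\geq0}R_k$, $R_0=\C$, and the $\C^*$-action is effective. We put $Y=\Proj R$ and write $\Delta=\sum(1-\frac1{m_i})\Delta_i$ for the branch divisor. The pair $(Y,\Delta)$ is \emph{locally toric}: analytically near each point, $Y$ is toric and $\Delta$ is supported on the toric boundary. An element of $R_k$ cuts out on $Y$ a $\Q$-divisor of class $kL$, for a fixed ample class $L$.

We use the following results of Koll\'ar (\cite[Theorems~1.5 and 5.7, and Section~4]{Ko05}) together with Smale's classification (\cite{Sm62}).

\begin{lemma}\label{lemma:Kollar}
Taking quotients is a bijection from cones whose links are simply connected rational homology spheres to locally toric Fano orbifolds with Picard rank one and trivial orbifold fundamental group. For such a cone the following hold.
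\begin{enumerate}
\item The ring $R$ is factorial.
\item The curves $\Delta_i$ are smooth, and the link is $S^5$ if and only if they are all rational.
\item If $\Delta=0$, then $\Cl(Y)=\Z L$, the orders of the singular points of $Y$ are pairwise coprime, and $1/L^2$ is their product.
\end{enumerate}
\end{lemma}

Koll\'ar states the bijection for orbifolds with cyclic local groups. This is the same thing here, since the hypotheses force the $m_i$ to be pairwise coprime.

Let $X$ be a cone with link $S^5$. It has a nowhere vanishing $3$-form $\Omega$, homogeneous of some degree $I>0$. We have
\[-(K_Y+\Delta)\equiv IL,\qquad\nu=I^3L^2=I\,(K_Y+\Delta)^2.\]

In Section~\ref{section:pre} we fix a universal integer $\ell$ coming from the theory of complements. A homogeneous prime of $R$ is called \emph{small} if its degree is at most $2\ell I$. Small primes are counted up to scalars, and there is always at least one.

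We divide the cones according to the number of small primes. If there is only one, then its level set is a log Calabi-Yau surface, and we recover $Y$ from this surface. If there are two, then they fibre $X$ in affine conics, and we recover the equations of $X$ from the fibration. The phrase ``$\nu$ is small'' means that $\nu$ is less than a suitable universal constant.

\begin{theorem}\label{theorem:one}
Let $X$ be a K-stable cone with link $S^5$ and small $\nu$. If it has only one small prime, then $(Y,\Delta)$ is of elliptic or nodal type. Conversely, each orbifold of these types is the quotient of a cone with link $S^5$, and it is K-stable if $\nu$ is small.
\end{theorem}

\begin{theorem}\label{theorem:two}
Let $X$ be a K-stable cone with link $S^5$ and small $\nu$. If it has at least two small primes, then it is one of $\mathrm D_1$, $\mathrm D_2$, $\mathrm D_3$, $\mathrm F$ in the table. Conversely, these cones have link $S^5$, and they are K-stable if $\nu$ is small.
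\end{theorem}

The Main Theorem follows from these two statements and Theorems~\ref{theorem:YTD}, \ref{theorem:CS} and \ref{theorem:XZ}. They are proved in Sections~\ref{section:one} and \ref{section:two}.

\section{Preliminaries}\label{section:pre}

By a \emph{valuation} we mean a $\C^*$-invariant divisorial valuation of $\C(X)$, up to a positive rational factor. It need not have a centre on $X$. Its log discrepancy $A(v)$ is computed from the form $\Omega$. We set
\[S(v)=I\cdot\lim_{k}\frac1k\bigl(\text{average of }v\text{ over a basis of }R_k\text{ compatible with }v\bigr).\]
For $\mu\in\Q$, the twist $v+\mu\deg$ takes the value $v(f)+\mu k$ on $f\in R_k$. Twisting adds $\mu I$ to both $A$ and $S$.

Up to twisting, valuations other than the multiples of $\deg$ correspond to divisors over $Y$, and $A$ and $S$ are the usual invariants of those divisors. The pair $(Y,\Delta)$ is K-stable if and only if $A(v)>S(v)$ for all such $v$ (\cite{BJ20}, \cite{FO18}, \cite{LXZ22}). If $v\geq0$ on $R$, then for every homogeneous $f$ of positive degree we have (\cite{BJ20})
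\begin{equation}\label{equation:ST}
S(v)\geq\frac{I\,v(f)}{3\deg f}.
\end{equation}

\begin{lemma}\label{lemma:complement}
There is a positive integer $\ell$ with the following property. For every cone with link $S^5$, there is a non-zero $\phi\in R_{\ell I}$ such that $A(v)\geq v(\phi)/\ell$ for all valuations $v$. If $(Y,\Delta)$ is not K-stable, then $\phi$ can be chosen so that $v(\phi)/\ell=A(v)\leq S(v)$ for some $v$ that is not a multiple of $\deg$.
\end{lemma}
\begin{proof}
The coefficients of $\Delta$ are standard. By \cite[Theorem~1.7]{Bi19} (see also \cite{Sh00}), there are a universal $\ell$ and a log canonical pair $(Y,\Delta^+)$ with $\Delta^+\geq\Delta$ and $\ell(K_Y+\Delta^+)\sim0$. The corresponding invariant pluricanonical form on $X$ is $\Omega^{\ell}/\phi$ with $\phi\in R_{\ell I}$. The number $A(v)-v(\phi)/\ell$ is a log discrepancy of $(Y,\Delta^+)$.

If $(Y,\Delta)$ is not K-stable, then some divisor $E$ with $A\leq S$ is a log canonical place of a $\Q$-complement (\cite{BLX22}, \cite{LXZ22}). We argue as in \cite[Theorem~3.5]{BLX22}. Extract $E$, give it coefficient one, run an anticanonical minimal model program, and apply Birkar's theorem. The coefficients are still standard or one. So $E$ is a log canonical place of an $\ell$-complement for a universal $\ell$.
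\end{proof}

We keep the notation $\Delta^+$ for the complement attached to $\phi$.

\begin{lemma}\label{lemma:not-klt}
If $\nu$ is small, then $(Y,\Delta^+)$ is not klt.
\end{lemma}
\begin{proof}
Otherwise $(Y,\Delta)$ is $\frac1\ell$-log canonical, and in particular $m_i\leq\ell$. Then $Y$ lies in a bounded family by \cite{Al94}. So the Cartier index of $K_Y+\Delta$ is bounded, and $\nu\geq(K_Y+\Delta)^2$ is bounded from below.
\end{proof}

We use freely the classification of log canonical surface singularities and the theory of the different (\cite{Ko13}).

\section{Proof of Theorem~\ref{theorem:one}}\label{section:one}

Let $w$ be the only small prime, let $e=\deg w$, and let $D\subset Y$ be its curve. Then $\phi$ is a power of $w$. Put $c=I/e$. We have $\frac1\ell\leq c\leq1$ and $\Delta^+=\Delta+\frac cmD$, where $m$ is the multiplicity of $D$ in the orbifold. The ring $R/(w)$ is Gorenstein with $a$-invariant $e-I$. Hence
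\begin{equation}\label{equation:genus}
h^1(D,\mathcal O_D)=\dim\bigl(R/(w)\bigr)_{e-I}.
\end{equation}

\medskip
\textbf{Step A.} Suppose that $c<1$. We show that $(Y,\Delta)$ is of elliptic type.

Since $0<e-I<e$ and $w$ is the only small prime, we have $R_{e-I}=0$. So $D\cong\PP^1$ by \eqref{equation:genus}. By Lemma~\ref{lemma:not-klt} there is a point $P\in D$ where $(Y,\Delta^+)$ is not klt. As $c<1$, the surface $\{w=0\}$ is singular along the orbit over $P$. Fixed loci of finite groups in $X\setminus0$ are smooth, so $m=1$. For the same reason $D$ is not a toric boundary curve at $P$.

\begin{claim}
There is a toric extraction $\wt Y\to Y$ of one curve $E$ over $P$ such that $\wt D$ meets $E$ once, transversally, at a point of the open orbit of $E$.
\end{claim}

Suppose that $Y$ is singular at $P$. Since $D$ is smooth, it has intersection number one with the fundamental cycle of the minimal resolution. If it meets the exceptional locus away from the torus-fixed points, we let $E$ be the component that it meets. Otherwise it passes through a fixed point at an end of the chain. There it is transversal to one boundary curve and has finite contact $j$ with the other. The blow-up with weights $(1,j)$ then gives $E$. The last argument also applies if $Y$ is smooth at $P$. This proves the claim.

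\medskip
The pair $(\wt Y,E+\wt\Delta+c\wt D)$ is purely log terminal (plt) along $E$. Since $(Y,\Delta^+)$ is log canonical but not klt at $P$, we obtain
\begin{equation}\label{equation:crepant}
K_{\wt Y}+E+\wt\Delta+c\wt D\equiv0.
\end{equation}
In particular the different on $E$ has degree two. It is supported on the two torus-fixed points and on $E\cap\wt D$. All its coefficients are less than one, so all three points occur.

\begin{claim}
We have $\wt D^2<0$.
\end{claim}

Suppose that $\wt D^2>0$. By \eqref{equation:crepant}, $\wt D-E\equiv K_{\wt Y}+\wt\Delta+(1+c)\wt D$. So $H^1(\wt Y,\wt D-E)=0$ by Kawamata-Viehweg vanishing. Since $\wt D|_E=\mathcal O_{\PP^1}(1)$, we get $h^0(\wt D)\geq2$.

Suppose that $\wt D^2=0$. The surface $\wt Y$ is of Fano type, so a multiple $j\wt D$ is a fibre of a ruling. By \eqref{equation:crepant}, $j=E\cdot j\wt D\leq2$.

In both cases $R$ has an element of degree $e$ or $2e$ that is not a multiple of a power of $w$. This gives a second small prime, and the claim follows.

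\medskip
Now $(K_{\wt Y}+E+\wt\Delta+\wt D)\cdot\wt D=(1-c)\wt D^2<0$, and $E$ contributes one to the different on $\wt D$. The rest of this different therefore has degree less than one. Hence $(\wt Y,\wt\Delta+\wt D)$ is plt along $\wt D$. Moreover, at most one point of $\wt D$ is singular on $\wt Y$ or lies on $\wt\Delta$.

At that point, or at any point of $\wt D\setminus E$ if there is none, choose a curve germ $\Gamma$ that contains the support of $\wt\Delta$ and makes $\wt D+\Gamma$ a toric boundary. Then $(\wt Y,E+\wt D+\Gamma)$ is log canonical near $\wt D$, and $(K_{\wt Y}+E+\wt D+\Gamma)\cdot\wt D=0$.

Contract $\wt D$ by $\wt Y\to Y_0$. We obtain a plt pair $(Y_0,E+\Delta_0)$ with $K_{Y_0}+E+\Delta_0\equiv0$ and $E$ ample. The divisor $\wt D$ is a log canonical place of the log canonical germ $(Y_0,E+\Gamma)$.

The group $G=\mu_e$ acts faithfully on the smooth irreducible surface $U=\{w=1\}\subset X$, and $U/G=Y\setminus D=Y_0\setminus E$. Let $Z$ be the normalization of $Y_0$ in $\C(U)$, and let $B=Z\setminus U$. The pair $(Z,B)$ is crepant over $(Y_0,E+\Delta_0)$, so it is plt. The form $\Omega/dw$ on $U$ has divisor $-B$ on $Z$. Thus $K_Z+B$ is Cartier and trivial. It follows that $Z$ is a smooth del Pezzo surface and $B$ is a smooth anticanonical curve.

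The degree filtration on $\mathcal O(U)=R/(w-1)$ has associated graded ring $R/(w)$, which is a domain. So minus the degree is a $G$-invariant valuation $v$ of $\C(U)$. Its value group is $\Z$ because $m=1$, and it restricts to $e\cdot\ord_D$ on $\C(Y)$. Its centre is a $G$-fixed point $o\in B$.

The pull-back of $(Y_0,E+\Gamma)$ is a log canonical pair with reduced boundary at the smooth point $o$. So it has normal crossings, and its log canonical place $v$ is monomial. Let $(\alpha,\beta)$ be the weights of $v$, where $\alpha$ is the weight of the equation of $B$. On the graded piece of value $j$, a suitable generator of $G$ acts by $e^{2\pi ij/e}$. Hence $G$ acts at $o$ as $\frac1e(\alpha,\beta)$.

The log discrepancy of $v$ with respect to $(Z,B)$ is $\beta$, and by \eqref{equation:crepant} it also equals $e(1-c)$. Let $n$ be the order of the group by which $G$ acts on $B$. The different of $E$ at the image of $o$ is $1-\frac1n$, and it is also $c$. So $\beta=e/n$. The map $B\to E$ has three branch points, so $n\in\{3,4,6\}$. The inequality $E^2<0$ on $\wt Y$ means that $\alpha>d\beta$.

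The open set $\{w\neq0\}=(U\times\C^*)/G$ has trivial Picard group. Since $G$ is cyclic and $U$ has only constant units, every invariant line bundle on $U$ can be linearized. Thus $\Pic(U)^G=0$, that is, $\Pic(Z)^G=\Z K_Z$. The last condition of Definition~\ref{definition:E} follows from Lemma~\ref{lemma:Kollar}~(2). So $(Y,\Delta)$ is of elliptic type.

\medskip
\textbf{Step B.} Suppose that $c=1$. We show that $Y$ is of nodal type.

By \eqref{equation:genus}, $D$ has arithmetic genus one. So it is not a branch curve. The invariant form $\Omega/w$ descends to a rational $2$-form on $Y$ with divisor $-\Delta^+$. Hence $\Delta^+$ is integral, $\Delta=0$, and $K_Y+D\sim0$.

If $D$ is smooth, then $Y$ is Gorenstein and $\nu\geq1$. So $D$ has a node $P$, the pair $(Y,D)$ is toric at $P$, and $Y$ is smooth along $D\setminus P$. Let $r$ be the order of $Y$ at $P$. The other singular points are of types $\mathrm A_{a_i-1}$. Each $a_i$ divides $\deg w=I$, because $w$ does not vanish at these points. By Lemma~\ref{lemma:Kollar}~(3), the number
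\[\kappa:=rD^2=I^2\big/\textstyle\prod a_i\]
is an integer divisible by $\prod a_i$.

On the minimal resolution $\widehat Y$, the reduced preimage $\widehat D$ of $D$ is an anticanonical cycle. The determinant of its intersection matrix is $\pm\kappa$. The Euler number of its complement is
\[\chi=2+\textstyle\sum(a_i-1).\]
Both $\kappa$ and $\chi$ are unchanged if we blow up nodes of the cycle or contract $(-1)$-curves in it.

\begin{claim}
After such operations, there is a ruling for which the cycle contains a smooth fibre and two disjoint sections.
\end{claim}

Contract $(-1)$-curves in the cycle as long as possible. The cycle is not negative semi-definite. So it is now irreducible, or it has a component with non-negative square. By blowing up nodes we can reach a cycle of length at least four with a component of square zero, which gives the ruling. There are two exceptions:
\begin{itemize}
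\item the cycle is irreducible of square $\kappa\leq4$, and then $\chi=11-\kappa$;
\item the cycle has two components, of squares $0$ and $-j\leq0$, and then $\kappa=4$ and $\chi=6+j$.
\end{itemize}
In both cases $\kappa\leq4$ and $\chi\geq6$. But $\kappa\leq4$ implies $\prod a_i\leq4$, and hence $\chi\leq5$. This proves the claim.

\medskip
We now construct a toric model as in \cite[Proposition~1.3]{GHK15}, keeping track of the singular points. By adjunction, a component of a reducible fibre that is not in the cycle is either a $(-1)$-curve meeting the cycle once, or a $(-2)$-curve disjoint from it. These $(-2)$-curves are exactly the exceptional curves over the points $\mathrm A_{a_i-1}$.

One fibre contains the part of the cycle that joins the two sections. A $(-1)$-curve in a fibre meets at most two other components. So the rest of this fibre consists of chains with squares $-1,-2,\ldots,-2$, each attached to the cycle by its $(-1)$-curve. Every other reducible fibre is a chain with squares $-1,-2,\ldots,-2,-1$.

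Contract the attached chains, and contract each of the other reducible fibres from one end. We reach a toric surface. If $s$ chains have been contracted, of lengths $a_1,\ldots,a_s\geq1$, then $\sum a_i=\chi=2+\sum(a_i-1)$. Thus $s=2$. Denote the two lengths by $a\leq b$. Let $C_1,C_2$ be the two $(-1)$-curves, and let $B_1,B_2$ be the components of the cycle that they meet.

Once its chain of $(-2)$-curves is contracted, $C_1$ has square $-1/a$. As $Y$ has Picard rank one, $B_1\neq D$. So $B_1$ is a toric divisor over $P$, say with weights $(p_1,p_2)$ in the orbifold chart. On the surface of Picard rank two that extracts $B_1$, the curve $\wt D$ is orthogonal to the negative curve $C_1$. Hence
\[0<r\wt D^2=\kappa-\frac{(p_1+p_2)^2}{p_1p_2},\]
and $\kappa\geq5$. In the same way $B_2\neq D$. Also $B_2\neq B_1$, since a surface of Picard rank two cannot contain two disjoint negative curves.

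Extract $B_1,B_2$ from $Y$ and contract $C_1,C_2$. We obtain a toric surface with three rays $v_1,v_2,\rho$, corresponding to $B_1,B_2,D$. The fundamental group of the smooth locus of $Y$ is the quotient of the lattice by the meridians $av_1,bv_2,\rho$ of $C_1,C_2,D$. It is trivial if and only if the toric surface is a well-formed $\PP(m_1,m_2,k)$ with $\gcd(abk,bm_1,am_2)=1$. In particular $a$ and $b$ are coprime.

The group $\Cl(Y\setminus D)$ has order $abk$. So $I=abk$ and $\kappa=abk^2$. After the two weighted blow-ups we have
\[B_1^2=\frac{m_1}{km_2}-a,\qquad B_2^2=\frac{m_2}{km_1}-b,\qquad B_1\cdot B_2=\frac1k.\]
The order $r$ is $km_1m_2$ times the determinant of this intersection matrix, which is the formula in Definition~\ref{definition:N}.

It remains to bound $\kappa$. Let $v$ be the monomial valuation at $P$ with weights $(p_1,p_2)$, so that $A(v)=p_1+p_2$. Let $\eta\leq T$ be its nef and pseudoeffective thresholds with respect to $-K_Y$. On a surface of Picard rank one, the Zariski decomposition gives
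\begin{equation}\label{equation:eta}
\eta T=\kappa p_1p_2,\qquad S(v)=\tfrac13(\eta+T).
\end{equation}
See \cite[Section~6]{LXZ22} for this computation in the case of a nodal plane cubic. For $p_1=p_2=1$ we get $S(v)\geq\frac23\sqrt\kappa$. So K-stability forces $\kappa\leq8$. The solutions of $5\leq abk^2\leq8$ with coprime $a\leq b$ are the six triples in Definition~\ref{definition:N}.

\medskip
\textbf{Step C.} We prove the converse for the elliptic type.

Let $F$ be the exceptional curve of the weighted blow-up of $Z$. Let $\wt Y$ be the quotient by $G$, and let $E,\wt D\subset\wt Y$ be the images of $B,F$. The group $G$ fixes $F$ pointwise. A toric computation shows that $\wt Y$ is smooth at $E\cap\wt D$ and that $\wt\Delta$ avoids this point.

The map $B\to E$ has only two other branch points. So at most two points of $E$ are singular on $\wt Y$ or lie on $\wt\Delta$. Hence $(Y,\Delta)$ is toric at the image of $E$. It is clearly locally toric elsewhere. It has Picard rank one, and $-(K_Y+\Delta)\equiv(1-\frac1n)D$.

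The class $K_Z$ is primitive, so $U=Z\setminus B$ is simply connected by \cite{No83}. The orbifold fundamental group of $Y\setminus D$ is therefore $G$. It is generated by a meridian of $D$. By Lemma~\ref{lemma:Kollar}, $(Y,\Delta)$ is the quotient of a cone with link $S^5$.

Since $\Pic(U)^G=0$, the prime $w$ of $D$ has degree $e$. Thus $I=e-\beta$. From $F^2=-1/\alpha\beta$ and $\wt B^2=d-\alpha/\beta$ we obtain the value of $\nu$ given in the introduction. In particular $\nu\geq\frac{8}{27}(e/\alpha)^2$.

Any other homogeneous prime $f$ defines a divisor $\Theta\in|jB|$ with $j\geq1$ that does not contain $B$. The order of $\Theta$ along $F$ is at most $\beta(\Theta\cdot B)=jd\beta$. So
\[\deg f=j\alpha-\ord_F\Theta\geq\alpha-d\beta.\]
If $\nu$ is small, then $\alpha/e$ is large, and $w$ is the only small prime.

The complement in Lemma~\ref{lemma:complement} is then $\Delta+(1-\frac1n)D$. This pair is crepant birational to the quotient of $(Z,B)$, so its only log canonical place is $E$. Since $\wt D^2<0$, the pseudoeffective threshold of $E$ is attained by $D$, and it equals $A(E)$. Thus $S(E)<A(E)$. Lemma~\ref{lemma:complement} shows that $(Y,\Delta)$ is K-stable.

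\medskip
\textbf{Step D.} We prove the converse for the nodal type.

The condition $r>0$ makes $B_1\cup B_2$ negative definite. This chain contracts to a cyclic quotient singularity $P$ of order $r$. The image $D$ of the third coordinate line is an anticanonical curve with a node at $P$. By the computations in Step~B and Lemma~\ref{lemma:Kollar}, $Y$ is the quotient of a cone with link $S^5$. We have $I=abk$, $\kappa=abk^2$ and $\nu=I\kappa/r$. So small $\nu$ means large $r$.

\begin{claim}
If $r$ is large, then the prime of $D$ is the only small prime.
\end{claim}

Let $P$ be of type $\frac1r(1,j)$, with $D$ given by the two axes, and let $jj'\equiv1\pmod r$. Computing $D^2$ on the minimal resolution gives $\kappa\equiv j+j'+2$. Hence $j^2-(\kappa-2)j+1\equiv0\pmod r$.

Let $C\neq D$ be a curve with $C\equiv\gamma D$ and $\gamma\leq2\ell$. Then $C\cdot D=\gamma\kappa/r<1$, so $C$ meets $D$ only at $P$. In the chart, its semi-invariant equation vanishes along the two axes to orders $\mu_1,\mu_2\geq1$. These satisfy $\mu_1+\mu_2=\gamma\kappa$ and $\mu_1\equiv j\mu_2\pmod r$. Therefore $r$ divides
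\[\mu_1^2-(\kappa-2)\mu_1\mu_2+\mu_2^2.\]
This number is bounded. It is non-zero because $\kappa(\kappa-4)$ is not a square for $5\leq\kappa\leq8$. This proves the claim.

\medskip
By Lemma~\ref{lemma:complement}, it is enough to test the log canonical places of $(Y,D)$. For $D$ itself, $S=\frac13$ and $A=1$. Let $v$ be monomial at $P$ with weights $(p_1,p_2)$, and write $A=p_1+p_2$.

If $T>\eta$, then $T$ is attained by a curve $C$ whose strict transform has negative square. If $C=D$, then $T=A$. Otherwise $\wt C\cdot\wt D\geq0$, which gives $T\leq\kappa p_1p_2/A$. If $T=\eta$, then $T$ is the geometric mean of these two numbers. In all cases \eqref{equation:eta} gives
\[3S(v)\leq A+\frac{\kappa p_1p_2}{A}\leq\Bigl(1+\frac\kappa4\Bigr)A\leq3A.\]

Suppose that $S(v)=A$. Then $\kappa=8$, $p_1=p_2$, and there is a curve $\wt C$ with $\wt C^2<0$ that is disjoint from $\wt D$. Let $E$ be the exceptional curve of $v$. Its two torus-fixed points have the same order $s$, and $s$ divides $r$. We have
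\[E^2=-r/s^2,\qquad E\cdot\wt D=2/s,\qquad\wt D^2=4/r.\]
Since $s\wt D$ is Cartier, $r\leq4s$. On the minimal resolution, $\wt C$ becomes a $(-1)$-curve that meets the cycle once. Hence $E\cdot\wt C=1$ and $\wt C^2\geq-1$. Expanding $E$ in the orthogonal basis $\wt D,\wt C$ gives $-r/s^2\leq r/s^2-1$. So $s^2\leq2r\leq8s$, and $r\leq32$.

Thus $Y$ is K-stable for large $r$. This completes the proof of Theorem~\ref{theorem:one}.\qed

\section{Proof of Theorem~\ref{theorem:two}}\label{section:two}
\setcounter{claim}{0}

\textbf{Step A.} We show that $X$ is fibred in affine conics.

Two distinct small primes are algebraically independent and form a regular sequence. So $R$ is free over the ring that they generate. The algebraic closure $R'$ of this ring in $R$ is therefore a finite normal graded extension of it. The map $X\to\Spec R'$ has one-dimensional fibres, and its general fibre is connected.

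The complement of the fibre over the vertex is simply connected, since we have removed a curve from $X\setminus0$. Its fundamental group surjects onto that of $\Spec R'\setminus0$. By Mumford's theorem (\cite{Mu61}), $R'=\C[z,w]$ for homogeneous elements $z,w$. Their degrees are at most $2\ell I$, and $R$ is free over $R'$.

Put $K=\C(z,w)$, and let $\Phi$ be the geometric generic fibre, a smooth affine curve. Write $\Omega=dz\wedge dw\wedge\omega$, where $\omega$ is a nowhere vanishing $1$-form on $\Phi$. The dual vector field is the derivation $\partial$ of $R$ defined by
\[dz\wedge dw\wedge df=(\partial f)\,\Omega.\]
Its degree is $\deg z+\deg w-I\leq4\ell I$. Set
\[\mu=L^2\deg z\deg w,\qquad\text{so that}\qquad\mu I\leq4\ell^2\nu.\]
For $f\in R_k\setminus R'$, comparing Hilbert functions gives $[\C(X):\C(z,w,f)]\leq\mu k$. Hence
\begin{equation}\label{equation:pole}
\text{an element of $R_k$ has at most $\mu k$ poles on the completion of $\Phi$,}
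\end{equation}
counted with multiplicity.

\begin{claim}
The form $\omega$ has a simple pole at each puncture of $\Phi$.
\end{claim}

Let $E$ be a puncture, and put $a_E=1+\ord_E\omega$. Suppose that $a_E\geq1$. Then $\partial$ raises the order of every pole at $E$ by $a_E$. Applying \eqref{equation:pole} to $\partial^jf$ for large $j$ gives $\mu\deg\partial\geq1$. This is impossible for small $\nu$.

Suppose that $a_E\leq-1$. The valuation $\ord_E+\mu\deg$ is non-negative on $R$ by \eqref{equation:pole}. Its log discrepancy is $a_E+\mu I<0$. This contradicts the klt property and proves the claim.

\medskip
Thus $\Phi$ is rational with two punctures. For a coordinate $u$ on $\Phi\cong\mathbb G_m$ we have $\partial=\sqrt\delta\,u\partial_u$ with $\delta\in K$. The punctures are conjugate over $K$ if and only if $\delta$ is not a square.

Let $M\subset R$ be the set of elements with at most simple poles at the punctures. It is a saturated graded $R'$-submodule of rank three. So it is reflexive, and hence free, with a homogeneous basis $1,x,y$. The derivation $\partial$ acts on $M$ with eigenvalues $0,\pm\sqrt\delta$. Therefore $\delta\in R'$, and $\deg\delta=2\deg\partial$.

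If $\delta$ is constant, then $\partial$ generates a second torus of automorphisms. This contradicts K-stability, so $\delta$ is not constant.

\begin{claim}
The polynomial $\delta$ is squarefree.
\end{claim}

Let $h$ be a prime of $R'$ with $l=\ord_h\delta\geq2$. Take a prime divisor of $X$ over $h$. Extend its valuation to a valuation $v_0$ of $K(\sqrt\delta)(u)$, normalized by $v_0(h)=1$. Define the Gauss valuation
\[v\Bigl(\sum c_iu^i\Bigr)=\min_i v_0(c_iu^i),\qquad c_i\in K(\sqrt\delta).\]
Since $\Omega=\delta^{-1/2}\,dz\wedge dw\wedge du/u$, we have $A(v)=1-l/2\leq0$.

If $f=\sum c_iu^i\in R_k$, then only indices $|i|\leq\mu k$ occur, and
\[c_iu^i=\prod_{j\neq i,\ |j|\leq\mu k}\frac{\partial-j\sqrt\delta}{(i-j)\sqrt\delta}\,(f).\]
Hence $v(f)\geq-\mu kl$. So $v'=v+\mu l\deg$ is non-negative on $R$. It satisfies $A(v')\leq\mu lI$ and $v'(h)\geq1$. K-stability and \eqref{equation:ST} give $3\mu l\deg h\geq1$. But $l\deg h\leq\deg\delta\leq8\ell I$. This is a contradiction for small $\nu$.

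\medskip
In particular the punctures are conjugate. So $R\otimes K$ has no units outside $K$, and every prime $h$ of $R'$ remains prime in $R$. Let $Q(x,y)\in R'[x,y]$ be the primitive quadratic relation between $x$ and $y$.

\begin{claim}\label{claim:conic}
The inclusion $R'[x,y]/(Q)\subset R$ is an equality over $\Spec R'\setminus0$.
\end{claim}

It is an equality over $K$. Let $h$ be a prime of $R'$, with residue field $k(h)$. Suppose that both $x$ and $y$ are algebraic over $k(h)$ in $R/(h)$. Then $\partial x$ and $\partial y$ lie in $M\cap hR=hM$. So $\partial/h$ acts on $M$, and $h^2$ divides $\delta$. This has been excluded.

Hence the image of $k(h)[x,y]$ in the domain $R/(h)\otimes k(h)$ is the ring of an irreducible plane curve. It is not a line, because $M$ is saturated. So it is the conic $Q=0$. The inclusion is therefore injective modulo $h$, and it is an equality at $h$. Both sides are flat over $\Spec R'\setminus0$, and the claim follows.

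\medskip
The form $\Omega$ is then the Poincar\'e residue of $Q$, up to a constant. So $\delta$ is the discriminant of the quadratic part of $Q$, up to a constant. Completing the square over $K$, we write $Q$ as a binary quadratic form minus an element $N\in K$. By smoothness of $X$ and irreducibility of the fibres,
\begin{equation}\label{equation:N}
\ord_hN\in\{0,1\}\ \text{ if }h\nmid\delta,\qquad\ord_hN\in\{-1,0\}\ \text{ if }h\mid\delta.
\end{equation}
If $h\nmid\delta$, the fibre is a smooth conic or a pair of crossing lines, respectively. If $h\mid\delta$, it is a parabola or a pair of parallel lines, respectively. Moreover, by \eqref{equation:pole},
\begin{equation}\label{equation:large}
\deg N=\deg x+\deg y+\tfrac12\deg\delta\geq\frac2\mu\geq\frac{I}{2\ell^2\nu}.
\end{equation}

\medskip
\textbf{Step B.} We determine the equations.

Write $(\deg z,\deg w)=\gamma(q,p)$ with $p,q$ coprime. The homogeneous primes of $R'$ are $z$, $w$ and the binomials $z^p-\lambda w^q$. By \eqref{equation:N} and \eqref{equation:large}, there is a binomial $h\nmid\delta$ with $\ord_hN=1$.

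The two lines over $h$ are conjugate, so $\delta$ is not a square in $k(h)$. Parametrize the curve $h=0$ by $\tau$. Then $\delta$ restricts to a constant times $\tau^{\deg\delta/\gamma}$, so $\deg\delta/\gamma$ is odd.

The group $\mu_\gamma\subset\C^*$ fixes $R'$ and acts faithfully on $\Phi$. By the last paragraph its generator sends $\partial$ to $-\partial$. So it exchanges the punctures, and it has order two. Thus $\gamma=2$ and $\frac12\deg\delta$ is odd. By \eqref{equation:large}, exactly one of $x,y$ has odd degree, say $x$. Therefore, up to a constant in $\delta$,
\[Q=a_1x^2+a_2y^2+b_1y+b_0,\qquad\delta=a_1a_2,\qquad N=\frac{b_1^2}{4a_2}-b_0.\]
Put $y'=y+b_1/2a_2$. The curve $\Gamma\subset Y$ given by $x=0$ and $a_2y'^2=N$ is a branch curve. So it is rational by Lemma~\ref{lemma:Kollar}. It is a double cover of $\Proj R'$, branched at every binomial $h$ with $\ord_hN=1$. Hence there are at most two such binomials.

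By \eqref{equation:large}, $pq/I$ is now large. Since $p,q\leq\ell I$, both $p$ and $q$ are large. Also $\deg\delta<2pq$, so $\delta$ is a monomial. Therefore
\[N=z^iw^j\prod_{l=1}^s(z^p-\lambda_lw^q),\qquad s\in\{1,2\},\]
up to a constant.

Suppose that $s=2$ and that the exponent of $w$ in $N/a_2$ is odd. The function field of $\Gamma$ is obtained by adjoining a square root of $\theta^k(\theta-\lambda_1)(\theta-\lambda_2)$ to $\C(\theta)$, where $\theta=z^p/w^q$. Comparing exponents of $w$ shows that $qk$ has the parity of the exponent of $w$ in $N/a_2$. So $k$ is odd, and $\Gamma$ has genus one. This case is therefore excluded.

If $a_1$ or $a_2$ is constant, then $R'[x,y]/(Q)$ is free over $R'$, so it equals $R$. The polynomials $b_0,b_1$ have large degree and contain no linear terms. If the other coefficient were $zw$, then $X$ would be singular along the $x$-axis or the $y$-axis. Up to exchanging $z$ and $w$, three cases remain. In each of them we use that $\deg x=\frac12\deg(N/a_1)$ is odd and $\deg y=\frac12\deg(N/a_2)$ is even.

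\medskip
Case (a). $(a_1,a_2)=(1,z)$. Then $q$ is odd, and $p(s+j)+i$ is odd.

If $i=0$, then $p$ and $s+j$ are odd. Since $(s,j)=(2,1)$ has been excluded, we get $\mathrm D_1$ with $p$ odd. If $i=-1$, then $zN$ is a square modulo $z$, so $s+j$ is even. The pair $(s,j)=(1,1)$ gives $\mathrm D_2$, and $(2,0)$ gives $\mathrm D_3$.

\medskip
Case (b). $(a_1,a_2)=(z,1)$. Then $q$ is odd and $i=0$.

The fibre $y'^2=w^{sq+j}$ over $z=0$ is irreducible, so $s+j$ is odd. Hence $(s,j)=(1,0)$. Since $\deg y=pq$ is even, $p$ is even. After exchanging $x$ and $y$ we get $\mathrm D_1$ with $p$ even.

\medskip
Case (c). $(a_1,a_2)=(z,w)$. Then $p+q$ is odd, $i=0$, and $j\in\{-1,0\}$.

The fibre $y'^2=w^{sq+j-1}$ over $z=0$ is irreducible, so $sq+j$ is even. Since $\deg y=p(sq+j-1)$ is even, $p$ is even and $q$ is odd. The pair $(s,j)=(2,0)$ has been excluded, so $(s,j)=(1,-1)$. Thus
\[Q=z(x^2+z^{\frac p2-1}y)+w(y^2+w^{q-2}).\]
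The ring of $\mathrm F$ is free over $R'$ and agrees with $R'[x,y]/(Q)$ away from the origin. By Claim~\ref{claim:conic} it equals $R$.

\medskip
In each case we have used that $N$ determines $Q$ up to translating and rescaling $y$. Indeed, $b_1^2\equiv4a_2N\pmod{a_2}$. We have also rescaled the variables to normalize the constants.

\medskip
\textbf{Step C.} We check that $\mathrm D_1,\mathrm D_2,\mathrm D_3,\mathrm F$ have link $S^5$.

These varieties satisfy \eqref{equation:N}, so they are smooth over $\Spec R'\setminus0$. The fibre over the origin is the $y$-axis or the $t$-axis, and they are smooth along it away from the vertex. They are graded complete intersections with $I>0$. Hence they are klt, and their links are simply connected (\cite{Ha71}).

By the parity conditions, every prime of $R'$ remains prime in $R$. The generic fibre has finite Picard group. So $\Cl(X)$ is finite, and the link is a rational homology sphere.

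A branch curve is either the image of a component of a conic or the curve $\Gamma$ fixed by $-1\in\C^*$. If $s=1$, then $\Gamma$ has at most three branch points over $\Proj R'$, so it is rational. For $\mathrm D_3$ it is rational because the exponent $k$ in Step~B is even. Lemma~\ref{lemma:Kollar} shows that the link is $S^5$.

\medskip
\textbf{Step D.} We decide which of these cones are K-stable, for large $p$ and $q$.

We now use the equations as they stand in the table. So $(a_1,a_2)=(1,z)$ for $\mathrm D_1,\mathrm D_2,\mathrm D_3$, and $(a_1,a_2)=(z,w)$ for $\mathrm F$. Put
\[u=\sqrt{a_1}\,x+\sqrt{-a_2}\,y',\qquad\bar u=\sqrt{a_1}\,x-\sqrt{-a_2}\,y',\qquad u\bar u=N.\]
Let $v_z$ be the valuation that is monomial in $z,w,u$ with $v_z(z)=1$, $v_z(w)=0$ and $v_z(u)=v_z(\bar u)$. Define $v_w$ in the same way, with the roles of $z$ and $w$ exchanged.

\begin{claim}
Suppose that $p$ and $q$ are large and that $p/q$ lies between $\frac15$ and $5$. Then the cone is K-stable if and only if $A>S$ for both $v_z$ and $v_w$.
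\end{claim}

The condition is clearly necessary, for any $p$ and $q$. For sufficiency, let $\phi$ be as in Lemma~\ref{lemma:complement}. The degrees of $x$, $y$, $t$ and of the binomials exceed $\ell I$. So $\phi$ is a monomial in $z$ and $w$. Write $\delta^{1/2}\phi^{1/\ell}=z^{c_1}w^{c_2}$. Log canonicity at $v_z$ and $v_w$ gives $c_1,c_2\leq1$, and comparing degrees gives $c_1=c_2=1$. Thus $\Omega^\ell/\phi$ is a power of
\[\frac{dz}{z}\wedge\frac{dw}{w}\wedge\frac{du}{u}.\]
Its log canonical places are the valuations that are monomial in $z,w,u$.

Fix the values on $z$ and $w$, and let $v_\tau$ be the monomial valuation with $v_\tau(u)-v_\tau(\bar u)=\tau$. The number $A(v_\tau)$ does not depend on $\tau$. For homogeneous $f\in R$, the function $v_\tau(f)$ is concave in $\tau$. It is also even, because $-1\in\C^*$ exchanges $u$ and $\pm\bar u$ and sends $f$ to $\pm f$. Hence $S(v_\tau)\leq S(v_0)$.

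Up to twisting and scaling, $v_0$ is $v_z$, $v_w$, or trivial. If it is trivial, then $v_\tau$ is a negative multiple of the pole order on $\Phi$, so $S(v_\tau)<0=A(v_\tau)$. The claim now follows from Lemma~\ref{lemma:complement}.

\medskip
Let $v$ be $v_z$ or $v_w$. Then $A(v)=1-\frac12v(\delta)$. On $K(y')$, the valuation $v$ is monomial in $z,w,y'$, with $2v(y')=v(N/a_2)$. By inspection $v(b_1^2/a_2)\geq v(N)$. So $v$ is also monomial in $z,w,y$, with $v(y)=v(y')$.

For $\mathrm D_1,\mathrm D_2,\mathrm D_3$ put $t=y$. In all four cases $v$ is monomial in $z,w,t$, and
\[\frac{v(t)}{\deg t}=\frac{v(N/\delta)}{\deg(N/\delta)}.\]
The ring $R$ is free over $\C[z,w,t]$, with basis $1,x$ or $1,x,y,xy$. The valuation $v$ is invariant under $x\mapsto-x$, and its restriction to $K(y)$ is invariant under $y\mapsto-y$. So the resulting monomial basis of $R$ is compatible with $v$, and
\[S(v)=\frac I3\left(\frac{v(z)}{2q}+\frac{v(w)}{2p}+\frac{v(N/\delta)}{\deg(N/\delta)}\right).\]
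Put $n=\frac12\deg(N/\delta)$. The data are as follows.
\[\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c}
&I&v_z(N/\delta)&v_w(N/\delta)&n\\\hline
\mathrm D_1&2p+q&-1&0&(p-1)q\\
\mathrm D_2&2p+q&-2&1&pq+p-2q\\
\mathrm D_3&2p+q&-2&0&2(p-1)q\\
\mathrm F&p+q&-1&-2&pq-2p-q
\end{array}\]
The two inequalities $A>S$ become
\begin{align*}
\mathrm D_1,\mathrm D_3:&\qquad2(p-q)<\frac{2p+q}{p-1},&&q<4p;\\
\mathrm D_2:&\qquad2(p-q)<\frac{2q(2p+q)}{n},&&4p-q>\frac{p(2p+q)}{n};\\
\mathrm F:&\qquad p-2q<\frac{q(p+q)}{n},&&q-2p<\frac{2p(p+q)}{n}.
\end{align*}
For large $p$ and $q$, they force $\frac15<p/q<5$. Near the corresponding boundary rays, the five fractions tend to $3$, $6$, $\frac32$, $\frac32$ and $3$, in the order in which they appear.

Only two cases are not decided by these limits. For $\mathrm D_2$ with $q=p-3$, the fraction is
\[6\cdot\frac{p^2-4p+3}{p^2-4p+6}<6,\]
so the inequality fails. For $\mathrm F$ with $q=2p+3$, the fraction is
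\[\frac{6p^2+6p}{2p^2-p-3}>3,\]
so the inequality holds. Together with the parity and coprimality conditions, this gives exactly the ranges in the Main Theorem.

Finally, within these ranges $\nu$ is small if and only if $p$ and $q$ are large. This completes the proof of Theorem~\ref{theorem:two}.\qed

\end{document}
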